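\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\dx}{\mathrm{d}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\USp}{\mathrm{USp}}

\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}

\begin{document}

\title{A non-automorphic Euler product of degree four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11M41; Secondary 11F66, 11M26, 11N05}
\keywords{Analytic $L$-functions, converse theorems, primes in short intervals}

\begin{abstract}
Let $\gamma(s)$ be a self-dual Gamma factor of degree four, for instance that of an abelian surface over $\Q$, and let $N$ be a large integer. Assuming the Riemann Hypothesis for $\zeta(s)$, we prove that there are matrices $A_p\in\USp(4)$ for which
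\[
  \Lambda(s)=N^{s/2}\gamma(s)\prod_{p\nmid N}\det(I-A_pp^{-s})^{-1}
\]
is entire of order one and satisfies $\Lambda(s)=\Lambda(1-s)$, although it is not automorphic and has a real zero in $(8/9,1)$.
\end{abstract}
\maketitle

\section{Introduction}

We consider the question whether a polynomial Euler product with a functional equation of the usual kind must come from an automorphic form. Farmer, Pitale, Ryan \& Schmidt \cite{FPRS} gave this question a precise form. Their \emph{tempered analytic $L$-functions} have integral degree and conductor, Gamma factors of automorphic type, and polynomial Euler factors obeying the Ramanujan bound, and they conjectured that all such functions are automorphic. We show that the conjecture fails in degree four.

Put $\Gamma_{\R}(s)=\pi^{-s/2}\Gamma(s/2)$ and
\[
  \gamma(s)=\prod_{j=1}^4\Gamma_{\R}(s+\kappa_j),
\]
where $\Re(\kappa_j)\ge0$ and the multiset of the $\kappa_j$ is invariant under complex conjugation. We call a polynomial \emph{admissible} if it is $\det(I-AT)$ for some $A\in\USp(4)$, that is, if it has the form $(1-z_1T+T^2)(1-z_2T+T^2)$ with $z_1,z_2\in[-2,2]$.

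\begin{Theorem}
\label{main}
Assume the Riemann Hypothesis \textup{(RH)} for $\zeta(s)$. Fix $\gamma(s)$ as above, $\varepsilon\in\{\pm1\}$, $\beta\in(8/9,1)$ and $w_0\ge2$. Let $N\ge N_0(\gamma,\beta,w_0)$ be an integer, and let an admissible polynomial $P_p$ be given for each prime $p\le w_0$ with $p\nmid N$. Then one can choose admissible polynomials $P_p$ for the remaining primes $p\nmid N$ so that
\[
  L(s)=\prod_{p\nmid N}P_p(p^{-s})^{-1}
\]
has the following properties.
\begin{enumerate}
\item[(i)] The function $\Lambda(s)=N^{s/2}\gamma(s)L(s)$ extends to an entire function of order one, bounded in vertical strips, and
\begin{equation}
\label{FE}
  \Lambda(s)=\varepsilon\Lambda(1-s).
\end{equation}
\item[(ii)] $L(s)$ has a real zero in $(\beta,1)$.
\item[(iii)] No automorphic representation of $\GL_4(\A_\Q)$ has local factor $P_p(p^{-s})^{-1}$ at all but finitely many $p$.
\end{enumerate}
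\end{Theorem}

For $(\kappa_j)=(1/2,1/2,3/2,3/2)$, equation \eqref{FE} is the Hasse--Weil functional equation of an abelian surface of conductor $N$. In this case $L(s)$ is a tempered analytic $L$-function with trivial central character. If $N$ is odd we may vary $P_2$, and so one functional equation has a continuum of such solutions. The function $L(s)$ is also an $L$-function in the sense of Iwaniec \& Kowalski \cite[\S5.1]{IK}, and by (ii) it violates the Riemann Hypothesis for that class.

RH enters only in Lemma~\ref{partition}, through Selberg's mean-square estimate for primes in short intervals. Pintz \cite{Pintz} refers to a recent proof of RH, which would make Theorem~\ref{main} unconditional. We have not examined that proof and therefore keep RH as a hypothesis. Our argument does not reach degree three, for the reason given at the end of \S\ref{settings}, and it says nothing about small conductors.

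In low degree a functional equation is very restrictive. This goes back to Hamburger \cite{Hamburger}. Kaczorowski \& Perelli classified the functions of degree one in the Selberg class and proved that there are none of degree between one and two \cite{KP1,KP7}. Conrey \& Farmer \cite{CF} showed that, in degree two and for certain small levels, an Euler product and a single functional equation imply modularity. In degrees three and four, Farmer, Koutsoliotas \& Lemurell \cite{FKL1,FKL2} located $L$-functions numerically from these two properties alone. The converse theorem for $\GL_4$, on the other hand, requires the functional equations of twists by $\GL_1$ and $\GL_2$; see Cogdell \& Piatetski-Shapiro \cite{CPS}. That paper also discusses Piatetski-Shapiro's non-automorphic examples in degree at least four. These agree with automorphic ones at almost all places, so they do not have property (iii).

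If either of the two properties is dropped, there is much more freedom. Davenport \& Heilbronn \cite{DH} exhibited Dirichlet series with a functional equation and zeros off the critical line. Seip \cite{Seip} constructed Euler products with prescribed zeros by choosing their coefficients on successive short intervals of primes, and we choose ours in a similar way. The expectation that a functional equation of degree $d>2$ leaves infinitely many coefficients free comes from the work of Kulikov, Nazarov \& Sodin \cite{KNS} on Fourier interpolation, since the nodes $n^{1/d}$ are denser than the critical nodes $n^{1/2}$. Heuristically, the functional equation prescribes the sums of the coefficients over intervals $[x,x+x^{1-2/d}]$, whereas in an Euler product we can adjust only the coefficients at primes. For $d=4$ not even RH is known to put a prime in each of these intervals. We shall only need the intervals with few primes to be rare.

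Our method rests on an exact analogue of the approximate functional equation of Hardy \& Littlewood \cite{HL}. If $\Phi(s)\Phi(1-s)=1$, then any function of the form
\begin{equation}
\label{shape}
  L_1(s)=D(s)+\Phi(s)D(1-s)
\end{equation}
satisfies $L_1(s)=\Phi(s)L_1(1-s)$. Given a slowly varying function $F$, we build an Euler product whose summatory function is $F+E$, where $E$ is small on average. We take $D$ to be the Mellin transform of $E$. Then \eqref{shape} says that $F$ is a certain integral transform of $E$, and we solve this equation by a fixed point theorem.

\section{Settings}
\label{settings}

We write $s=\sigma+it$. Let $w\ge w_0$ exceed a suitable absolute constant. We take $N$ large in terms of $\gamma$, $\beta$ and $w$, and we let $X$ be the largest power of $2$ not exceeding $N^{1/10}$. Implied constants may depend on $\gamma$, $\beta$ and $w$ unless they are called absolute, and $o(1)$ refers to $N\to\infty$. We also put
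\[
  \theta=\frac{101}{1000}<\frac19 .
\]

For $w_0<p\le w$ with $p\nmid N$ we set $P_p(T)=1+T^4$. For $p>w$ with $p\nmid N$ we look for a factor of the form
\[
  P_p(T)=1-a_pT-a_pT^3+T^4,
\]
where $a_p$ is real and
\begin{equation}
\label{ap-bound}
  a_p=0\quad\text{for }p\le X,
  \qquad
  |a_p|\le\frac1{2\log^3p}\quad\text{for }p>X.
\end{equation}
This polynomial is admissible, since the corresponding $z_1,z_2$ are the roots of $z^2-a_pz-2$, and these lie in $[-2,2]$ when $|a_p|\le1$. We factor $L=L_0L_1$, where
\[
  L_0(s)=\prod_{\substack{p\le w\\ p\nmid N}}P_p(p^{-s})^{-1},
  \qquad
  L_1(s)=\prod_{\substack{p>w\\ p\nmid N}}P_p(p^{-s})^{-1}
        =\sum_{n\ge1}\frac{b(n)}{n^s}.
\]
Thus $b$ is real and multiplicative, and
\begin{equation}
\label{divisor}
  |b(n)|\le d_4(n)\ll n^{1/1000}.
\end{equation}
For $p>w$ with $p\nmid N$ we have $b(p)=a_p$, $b(p^2)=a_p^2$ and $b(p^3)=a_p+a_p^3$, whence
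\begin{equation}
\label{low-powers}
  |b(p^j)|\le(\log p)^{-3}\qquad(1\le j\le3).
\end{equation}
By \eqref{divisor} and \eqref{low-powers} we get, with an absolute implied constant,
\begin{equation}
\label{sum-b}
  \sum_{m>1}\frac{|b(m)|}m
  \le\prod_{p>w}\Bigl(1+O\Bigl(\frac1{p\log^3p}\Bigr)\Bigr)-1
  \ll\frac1{\log^3w}.
\end{equation}
If $n\le X$, then $|b(n)|\le1$, and $b(n)=0$ unless $n$ is a fourth power. We put $B(x)=\sum_{n\le x}b(n)$.

In terms of $L_1$, equation \eqref{FE} reads $L_1(s)=\Phi(s)L_1(1-s)$, where
\[
  \Phi(s)=\varepsilon N^{1/2-s}\,
  \frac{\gamma(1-s)L_0(1-s)}{\gamma(s)L_0(s)}.
\]
This function is holomorphic for $0<\sigma<1$. By Stirling's formula it satisfies
\begin{equation}
\label{Phi-bound}
  \Phi(s)\ll N^{1/2-\sigma}(1+|t|)^{2-4\sigma}
\end{equation}
in each closed substrip. Let $E$ be a real measurable function on $(0,\infty)$ with
\[
  \|E\|=\int_0^\infty|E(x)|\,x^{-10/9}\,\dx x<\infty.
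\]
We define
\begin{equation}
\label{T-def}
  D(s)=s\int_0^\infty E(x)x^{-s-1}\,\dx x,
  \qquad
  \cT E(y)=\frac1{2\pi i}\int_{(8/9)}\Phi(s)D(1-s)\,y^s\,\frac{\dx s}s .
\end{equation}
The first integral converges absolutely on $\sigma=1/9$, and then the second does so by \eqref{Phi-bound}. The function $\cT E$ is real, and it is continuous on $[0,\infty)$ if we put $\cT E(0)=0$. Lemma~\ref{transform} below shows that
\begin{equation}
\label{T-bound}
  |\cT E(y_2)-\cT E(y_1)|
  \ll N^{-7/18}\,\|E\|\int_{y_1}^{y_2}y^{-1/9}\,\dx y
  \qquad(0\le y_1\le y_2).
\end{equation}

Accordingly, let $\cF$ be the set of real functions $F$ on $[0,\infty)$ such that
\[
  F(0)=0,\qquad
  |F(y_2)-F(y_1)|\le\int_{y_1}^{y_2}y^{-1/9}\,\dx y
  \qquad(0\le y_1\le y_2).
\]
This set is convex, and by the Arzel\`a--Ascoli theorem it is compact for locally uniform convergence. Each $F\in\cF$ is the primitive of a function $f$ with $|f(y)|\le y^{-1/9}$. We shall attach coefficients $a_p$ to every $F\in\cF$, and then solve the equation
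\begin{equation}
\label{fixed-point}
  F=\cT(B-F).
\end{equation}

\medskip
\noindent\textbf{Remark.}
In degree $d$, the proof of \eqref{T-bound} works on the lines $\sigma>1/2+3/(2d)$. We also need $\sigma<1$, and this is why the method stops short of $d=3$.

\section{Inserting primes}
\label{inserting}

Fix $F\in\cF$. In order to produce the real zero, we let $g(x)=-3x^{\beta-1}$ for $X<x\le2X$, and $g(x)=0$ otherwise.

We define the $a_p$ on the blocks $(Y,2Y]$, with $Y=X,2X,4X,\dots$, by induction. Suppose that they have been defined for $p\le Y$ and satisfy \eqref{ap-bound}. Then $b(n)$ is known for every composite $n\le2Y$. Let $k(n)$ be the largest integer whose fourth power divides $n$. We call $n\in(Y,2Y]$ \emph{exceptional} if $k(n)>Y^{1/20}$, and \emph{ordinary} otherwise. In particular, primes are ordinary.

We first replace the exceptional integers by a small density. In \S\ref{fourth-powers} we construct from their coefficients a step function $r$ on $(Y,2Y]$ such that
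\[
  R_1(x)=\sum_{\substack{Y<n\le x\\ n\text{ exceptional}}}b(n)-\int_Y^xr(y)\,\dx y
\]
satisfies
\begin{equation}
\label{R1}
  R_1(2Y)=0,\qquad
  \int_Y^{2Y}|R_1(x)|\,\dx x\ll Y^{1+\theta},
  \qquad\text{while}\quad r(x)\ll Y^{-1/25}.
\end{equation}

Next we use Lemma~\ref{partition} to partition $(Y,2Y]$ into intervals $I$ with
\begin{equation}
\label{cells}
  |I|\ge Y^{1/10},\qquad
  \sum_{p\in I}\log p\ge\frac{|I|}2,\qquad
  \sum_I|I|^2\ll Y^{11/10}.
\end{equation}
The partition does not depend on $F$. The integer $N$ has $O(\log N)$ prime factors and $Y\gg N^{1/10}$. Hence the number $\nu(I)$ of primes $p\in I$ with $p\nmid N$ is at least $|I|/(3\log Y)$. Let $I^*$ be the set of ordinary composite integers in $I$. In \S\ref{composites} we prove that
\begin{equation}
\label{comp-bound}
  \sum_{n\in I^*}|b(n)|
  \le\Bigl(\frac C{\log^3w}+o(1)\Bigr)\frac{|I|}{\log^4Y}
\end{equation}
with an absolute constant $C$, uniformly in $Y$, $I$ and $F$.

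For all $p\in I$ with $p\nmid N$ we now put
\begin{equation}
\label{ap-def}
  a_p=\frac1{\nu(I)}\Bigl(\int_I(f+g-r)(y)\,\dx y-\sum_{n\in I^*}b(n)\Bigr).
\end{equation}
The integrand is $O(Y^{-1/25}+Y^{\beta-1})$. Therefore \eqref{comp-bound} gives
\[
  |a_p|\le\Bigl(\frac{3C}{\log^3w}+o(1)\Bigr)\frac1{\log^3Y}
  \le\frac1{2\log^3(2Y)},
\]
provided that first $w$ and then $N$ are large enough. So \eqref{ap-bound} holds for $p\le2Y$, and the induction continues.

By \eqref{ap-def}, the function
\[
  R_2(x)=\sum_{\substack{Y<n\le x\\ n\text{ ordinary}}}b(n)-\int_Y^x(f+g-r)(y)\,\dx y
\]
vanishes at the endpoints of each $I$. Inside $I$ it is $O(|I|)$, by \eqref{ap-bound} and \eqref{comp-bound}. Thus \eqref{cells} yields $\int_Y^{2Y}|R_2(x)|\,\dx x\ll Y^{11/10}$. Put $R=R_1+R_2$ on each block. Since $R$ vanishes at the ends of the blocks, we obtain
\begin{equation}
\label{B-formula}
  B(x)=B(X)+\int_X^x(f+g)(y)\,\dx y+R(x)\qquad(x\ge X),
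\end{equation}
where
\begin{equation}
\label{R-bound}
  \int_Y^{2Y}|R(x)|\,\dx x\ll Y^{1+\theta}\qquad(Y=X,2X,4X,\dots).
\end{equation}
Let $E_F=B-F$. We have $|B(x)|\le x^{1/4}$ for $x\le X$ and $B(x)=0$ for $x<1$, and so
\begin{equation}
\label{E-pointwise}
  E_F(x)\ll
  \begin{cases}
    x^{8/9} & \text{if $0<x\le X$,}\\
    X+|R(x)| & \text{if $x>X$.}
  \end{cases}
\end{equation}
Together with \eqref{R-bound}, this shows that, uniformly for $F\in\cF$,
\begin{equation}
\label{E-bound}
  \int_0^\infty|E_F(x)|\,x^{-\sigma-1}\,\dx x\ll_\sigma X
  \qquad(\theta<\sigma<8/9).
\end{equation}

\subsection{The fixed point}

Taking $\sigma=1/9$ in \eqref{E-bound} we get $N^{-7/18}\|E_F\|\ll N^{-7/18+1/10}=o(1)$. By \eqref{T-bound}, the map $F\mapsto\cT E_F$ sends $\cF$ into itself when $N$ is large. We check in \S\ref{continuity} that this map is continuous. The Schauder--Tychonoff theorem states that a continuous map of a non-empty compact convex subset of a Hausdorff locally convex space into itself has a fixed point. Hence \eqref{fixed-point} has a solution $F\in\cF$. We fix such an $F$, the corresponding coefficients $a_p$, and $E=E_F$.

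\subsection{The functional equation}

By \eqref{E-bound}, the function $D(s)$ is holomorphic for $\theta<\sigma<8/9$, and it is $O_N(|s|)$ in each closed substrip. By \eqref{Phi-bound} we may move the line of integration in \eqref{T-def} to any abscissa $c\in(3/4,1-\theta)$. Since $F=\cT E$, we find that $F(y)\ll_{c,N}y^c$ for each such $c$. Mellin inversion then gives
\begin{equation}
\label{F-Mellin}
  s\int_0^\infty F(y)y^{-s-1}\,\dx y=\Phi(s)D(1-s)
  \qquad(3/4<\sigma<1-\theta).
\end{equation}
As $B=E+F$, the integral in
\begin{equation}
\label{L1-integral}
  L_1(s)=s\int_1^\infty B(x)x^{-s-1}\,\dx x
\end{equation}
converges absolutely for $\sigma>3/4$, and it continues $L_1$ to this half-plane. Recalling that $B$ vanishes on $(0,1)$, we deduce from \eqref{T-def} and \eqref{F-Mellin} that \eqref{shape} holds for $3/4<\sigma<8/9$. Equivalently,
\[
  \Lambda(s)=\Xi(s)+\varepsilon\,\Xi(1-s),
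  \qquad\text{where}\quad
  \Xi(s)=N^{s/2}\gamma(s)L_0(s)D(s).
\]

The functions $\gamma$ and $L_0$ have no poles for $\sigma>0$. Hence $\Lambda$ is holomorphic for $\sigma>3/4$, and $\Xi(s)+\varepsilon\,\Xi(1-s)$ is holomorphic for $1/9<\sigma<8/9$. It follows that $\Lambda$ continues to $\sigma>1/9$ and satisfies \eqref{FE} in the latter strip. Equation \eqref{FE} then extends it to an entire function.

Using \eqref{shape} for $1/2\le\sigma\le4/5$ and \eqref{L1-integral} for $\sigma\ge4/5$, we get $L(s)\ll_N|s|$ for $\sigma\ge1/2$. Moreover $L(s)\to1$ as $\sigma\to+\infty$. By Stirling's formula and \eqref{FE}, the function $\Lambda$ is bounded in vertical strips and has order one. This proves (i).

\subsection{The real zero}

We insert \eqref{B-formula} in \eqref{L1-integral} and integrate by parts. Since $\beta>8/9$, this gives
\begin{align*}
  L_1(\beta)
  &=\sum_{n\le X}\frac{b(n)}{n^\beta}
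   +\int_X^\infty\frac{f(x)+g(x)}{x^\beta}\,\dx x
   +\beta\int_X^\infty\frac{R(x)}{x^{\beta+1}}\,\dx x\\
  &\le\zeta(3)-3\log2+O(X^{8/9-\beta}),
\end{align*}
which is negative for large $N$. By \eqref{sum-b}, the Euler product for $L_1$ converges absolutely at $s=1$. Its factors are positive there, so $L_1(1)>0$. Hence $L_1$, and with it $L$, vanishes at a point of $(\beta,1)$. This proves (ii).

\subsection{Failure of automorphy}

Write $P_p(T)=\det(I-A_pT)$, and suppose that an automorphic representation as in (iii) exists. By Langlands \cite{Langlands}, it is a constituent of a representation induced from cuspidal representations $\pi_1,\dots,\pi_\ell$ of general linear groups. Outside a finite set $S$ of places, the eigenvalues of $A_p$ are then the Satake parameters of the $\pi_i$, taken together. All of them have modulus one, so each $\pi_i$ has unitary central character.

For unitary cuspidal representations, the partial Rankin--Selberg function $L^S(s,\pi_i\times\widetilde\pi_j)$ has a pole at $s=1$ if $\pi_i\simeq\pi_j$, and it has a finite non-zero limit as $s\to1+$ otherwise; see Jacquet \& Shalika \cite{JS} and Shahidi \cite{Shahidi}. Therefore
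\[
  \prod_{i,j}L^S(\sigma,\pi_i\times\widetilde\pi_j)
  =\exp\Bigl(\sum_{p\notin S}\sum_{k\ge1}\frac{|\operatorname{tr}A_p^k|^2}{kp^{k\sigma}}\Bigr)
\]
is unbounded as $\sigma\to1+$. However, the terms with $k\ge2$ contribute $O(1)$ to the double sum. So do those with $k=1$, because $\operatorname{tr}A_p=a_p$ for $p>w$ and $\sum a_p^2/p$ converges by \eqref{ap-bound}. This contradiction proves (iii).

To complete the proof of Theorem~\ref{main}, it remains to establish \eqref{T-bound}, \eqref{R1}, \eqref{cells}, \eqref{comp-bound} and the continuity of $F\mapsto\cT E_F$.

\section{Lemmas}

Let $\vartheta(x)=\sum_{p\le x}\log p$. Under RH we have
\begin{equation}
\label{Selberg}
  \int_Y^{2Y}\bigl(\vartheta(x+h)-\vartheta(x)-h\bigr)^2\,\dx x\ll hY\log^2Y
  \qquad(2\le h\le Y).
\end{equation}
This is essentially due to Selberg \cite{Selberg}; for this form see Saffari \& Vaughan \cite[Lemma~6]{SV}.

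\begin{Lemma}
\label{partition}
Assume RH, and let $Y$ be a sufficiently large power of $2$. Then $(Y,2Y]$ can be partitioned into intervals $I=(a,a']$ satisfying \eqref{cells}.
\end{Lemma}

\begin{proof}
Consider the intervals obtained from $(Y,2Y]$ by repeated bisection. Call such an interval $J$ \emph{rich} if $\sum_{p\in J}\log p\ge|J|/2$, and \emph{poor} otherwise. The whole block is rich by the Prime Number Theorem. Starting from it, we bisect an interval whenever both of its halves are rich and have length at least $Y^{1/10}$. The process ends with a partition having the first two properties in \eqref{cells}.

Let $J=(a,a+h]$ be poor, with $h\ge Y^{1/10}$. Then
\[
  \int_a^{a+3h/4}\bigl(\vartheta(x+h/4)-\vartheta(x)\bigr)\,\dx x
  \le\frac h4\sum_{p\in J}\log p<\frac{h^2}8,
\]
whereas the constant $h/4$ has integral $3h^2/16$ over the same range. By the Cauchy--Schwarz inequality,
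\[
  \int_J\bigl(\vartheta(x+h/4)-\vartheta(x)-h/4\bigr)^2\,\dx x\gg h^3.
\]
Hence \eqref{Selberg} shows that there are $O(Yh^{-2}\log^2Y)$ poor intervals of length $h$. Every member of our partition of length at least $2Y^{1/10}$ has a poor half, and there are $O(\log Y)$ possible lengths. We conclude that
\[
  \sum_I|I|^2\ll Y^{1/10}\cdot Y+Y\log^3Y\ll Y^{11/10}.\qedhere
\]
\end{proof}

\begin{Lemma}
\label{transform}
Inequality \eqref{T-bound} holds whenever $\|E\|<\infty$, with an implied constant depending only on $\gamma$ and $w$.
\end{Lemma}

\begin{proof}
Let $s=8/9+it$ and $H(t)=(1-s)\gamma(1-s)/\gamma(s)$. The function $H$ is continuous, and $H(-t)=\overline{H(t)}$. By Stirling's formula there is a constant $c_\gamma$ such that
\[
  H(t)=c_\gamma\,t^{-5/9}\exp\Bigl(-4it\log\frac t{2\pi e}\Bigr)+O(t^{-14/9})
  \qquad(t\ge1).
\]
The error term is integrable. For any real $u$, the phase $ut-4t\log(t/2\pi e)$ has second derivative $-4/t$. By the second derivative test \cite[Lemma~4.4]{Titchmarsh} and partial integration, the integral of $e^{iut}$ times the main term over any subinterval of $[V,2V]$ is
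\[
  \ll V^{-5/9}\,V^{1/2}=V^{-1/18}.
\]
Summing over $V=1,2,4,\dots$, we find that
\begin{equation}
\label{H-bound}
  \int_{-U}^UH(t)e^{iut}\,\dx t\ll1
\end{equation}
uniformly for $u\in\R$ and $U>0$.

On our line, $L_0(1-s)/L_0(s)$ is a series of the form $\sum_jc_je^{iu_jt}$, with real $u_j$ and
\[
  \sum_j|c_j|\le\prod_{p\le w}\frac{(1+p^{-8/9})^4}{(1-p^{-1/9})^4}\ll1.
\]
Applying \eqref{H-bound} to each term, we obtain
\[
  K_U(z):=\frac1{2\pi}\int_{-U}^U(1-s)\Phi(s)z^{s-1}\,\dx t
  \ll N^{-7/18}z^{-1/9}
\]
uniformly for $z>0$ and $U>0$.

Now let $F_U(y)$ be the integral defining $\cT E(y)$, restricted to $|t|\le U$. Since $D(1-s)=(1-s)\int_0^\infty E(x)x^{s-2}\,\dx x$, Fubini's theorem gives
\[
  F_U'(y)=\int_0^\infty E(x)K_U(xy)\,\frac{\dx x}x
  \ll N^{-7/18}\,\|E\|\,y^{-1/9}
  \qquad(y>0).
\]
We integrate this from $y_1$ to $y_2$ and let $U\to\infty$.
\end{proof}

\section{Contribution of the ordinary composite integers}
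\label{composites}

Here we prove \eqref{comp-bound}. We use only that $I\subset(Y,2Y]$ has length at least $Y^{1/10}$, and that \eqref{ap-bound} holds for $p\le Y$. Put $Z=Y^{1/100}$, so that $|I|\ge Z^{10}$. By \eqref{divisor}, any set of $O(|I|Z^{-2})$ integers contributes $o(|I|/\log^4Y)$, and we call such a set negligible. We may also restrict our attention to those $n$ with $b(n)\ne0$.

The number of $n\in I^*$ with $k(n)>Z$ is at most
\[
  \sum_{Z<k\le Z^5}\Bigl(\frac{|I|}{k^4}+1\Bigr)\ll|I|Z^{-3},
\]
so these are negligible.

Suppose that $k(n)\le Z$. Write $n=uv$, where $u$ is the product of the prime powers $p^j\,\|\,n$ with $j\ge4$. For such $j$ we have $j\le7\lfloor j/4\rfloor$. Hence $u\le Z^7$ and $v>Z^{93}$. If $v'>1$ divides $v$, then \eqref{low-powers} gives
\begin{equation}
\label{four-free}
  |b(v')|\le\prod_{p\mid v'}(\log p)^{-3}
  \le\Bigl(\sum_{p\mid v'}\log p\Bigr)^{-3}
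  \le\frac{27}{\log^3v'}.
\end{equation}
The middle inequality holds because $\log p>\log w\ge2$ for each of these primes.

Consider first those $n$ for which $v$ is a product of two coprime factors, both exceeding $Z$. By \eqref{four-free} we have $|b(n)|\ll d_4(u)/\log^6Y$. Since $u\le|I|$, the total contribution of these $n$ is
\[
  \ll\frac{|I|}{\log^6Y}\sum_u\frac{d_4(u)}u\ll\frac{|I|}{\log^6Y},
\]
where $u$ runs over the integers such that $p\mid u$ implies $p^4\mid u$.

Now assume that $v$ has no such factorization, and let $p^j$ be the largest prime power exactly dividing $v$. If $p^j\le Z$, then by multiplying the prime powers of $v$ together one at a time we would reach a factor in $(Z,Z^2]$. Its cofactor would be coprime to it and larger than $Z$, contrary to our assumption. Hence $p^j>Z$, and consequently $v/p^j\le Z$. We have shown that
\[
  n=mp^j,\qquad m\le Z^8,\qquad p\nmid m,\qquad 1\le j\le3.
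\]

For fixed $m$ and $j\in\{2,3\}$, distinct integers of this form in $(Y,2Y]$ differ by at least $Y^{1/2}$. Thus the cases $j=2,3$ account for $O(Z^8(1+|I|Y^{-1/2}))$ integers, which are negligible.

Finally let $j=1$. Then $m>1$, because $n$ is composite. Also $p>Z^{92}$, so $b(p)\ll(\log Y)^{-3}$. As $|I|/m\ge Z^2$, the Brun--Titchmarsh inequality shows that there are $O(|I|/(m\log Y))$ primes $p$ with $mp\in I$. By \eqref{sum-b}, these integers contribute
\[
  \ll\frac{|I|}{\log^4Y}\sum_{1<m\le Z^8}\frac{|b(m)|}m
  \ll\frac1{\log^3w}\cdot\frac{|I|}{\log^4Y}.
\]
All the implied constants in this section are absolute, and \eqref{comp-bound} follows.

\section{Contribution of the exceptional integers}
\label{fourth-powers}

Here we construct $r$ and prove \eqref{R1}. A separate argument is required because $b(p^4)$ is close to $-1$, however small $a_p$ may be.

Let $W$ be the power of $2$ with $Y^{1/4}\le W<2Y^{1/4}$. Divide $(Y,2Y]$ into intervals $J=(a,a+W]$, and set
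\[
  r(x)=\frac1W\sum_{\substack{n\in J\\ n\text{ exceptional}}}b(n)\qquad(x\in J).
\]
The number of $n\in J$ with $Y^{1/20}<k(n)\le Y^{1/5}$ is at most
\[
  \sum_{Y^{1/20}<k\le Y^{1/5}}\Bigl(\frac W{k^4}+1\Bigr)\ll Y^{1/5}.
\]
If $k(n)>Y^{1/5}$, then $n=mk^4$ with $m<2Y^{1/5}$. For fixed $m$, two such integers in $(Y,2Y]$ differ by more than $Y^{3/4}$, so at most one of them lies in $J$. Hence $J$ contains $O(Y^{1/5})$ exceptional integers, and \eqref{divisor} gives
\[
  r(x)\ll Y^{1/5+1/1000-1/4}\ll Y^{-1/25}.
\]

By construction $R_1$ vanishes at the endpoints of every $J$. On $J$ its absolute value is at most twice the sum of $|b(n)|$ over the exceptional $n\in J$. The whole block contains at most
\[
  \sum_{k>Y^{1/20}}\frac{2Y}{k^4}\ll Y^{17/20}
\]
exceptional integers. Using \eqref{divisor} once more, we get
\[
  \int_Y^{2Y}|R_1(x)|\,\dx x\ll W\,Y^{17/20+1/1000}\ll Y^{1+\theta}.
\]

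\section{Continuity of the construction}
\label{continuity}

In this section $N$ is fixed. The space $\cF$ is metrizable, so it is enough to consider a sequence $F_j\to F$ in $\cF$.

The partitions and the sets of ordinary and exceptional integers do not depend on $F$. The integral of $f$ in \eqref{ap-def} is the difference of the values of $F$ at the endpoints of $I$. The other terms in \eqref{ap-def} are polynomials in the $a_p$ with $p\le Y$. By induction on the blocks, each $b(n)$ is therefore a polynomial in finitely many values of $F$. It follows that $E_{F_j}\to E_F$ uniformly on bounded intervals.

By \eqref{R-bound} and \eqref{E-pointwise}, and because $\theta<1/9$, the contribution of the ranges $x<1/V$ and $x>V$ to $\|E_F\|$ tends to zero as $V\to\infty$, uniformly for $F\in\cF$. Hence $\|E_{F_j}-E_F\|\to0$. Applying \eqref{T-bound} to $E_{F_j}-E_F$ with $y_1=0$, we see that $\cT E_{F_j}\to\cT E_F$ locally uniformly. This completes the proof of Theorem~\ref{main}.

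\begin{thebibliography}{99}

\bibitem{CPS}
J.~W. Cogdell and I.~I. Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$, II}, J. reine angew. Math. \textbf{507} (1999), 165--188.

\bibitem{CF}
J.~B. Conrey and D.~W. Farmer, \emph{An extension of Hecke's converse theorem}, Internat. Math. Res. Notices (1995), no.~9, 445--463.

\bibitem{DH}
H.~Davenport and H.~Heilbronn, \emph{On the zeros of certain Dirichlet series}, J. London Math. Soc. \textbf{11} (1936), 181--185.

\bibitem{FKL1}
D.~W. Farmer, S.~Koutsoliotas and S.~Lemurell, \emph{Maass forms on $\GL(3)$ and $\GL(4)$}, Int. Math. Res. Not. (2014), no.~22, 6276--6301.

\bibitem{FKL2}
D.~W. Farmer, S.~Koutsoliotas and S.~Lemurell, \emph{Varieties via their $L$-functions}, J. Number Theory \textbf{196} (2019), 364--380.

\bibitem{FPRS}
D.~W. Farmer, A.~Pitale, N.~C. Ryan and R.~Schmidt, \emph{Analytic $L$-functions: definitions, theorems, and connections}, Bull. Amer. Math. Soc. \textbf{56} (2019), 261--280.

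\bibitem{Hamburger}
H.~Hamburger, \emph{\"Uber die Riemannsche Funktionalgleichung der $\zeta$-Funktion}, Math. Z. \textbf{10} (1921), 240--254.

\bibitem{HL}
G.~H. Hardy and J.~E. Littlewood, \emph{The approximate functional equation in the theory of the zeta-function, with applications to the divisor-problems of Dirichlet and Piltz}, Proc. London Math. Soc. (2) \textbf{21} (1923), 39--74.

\bibitem{IK}
H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ., vol.~53, 2004.

\bibitem{JS}
H.~Jacquet and J.~A. Shalika, \emph{On Euler products and the classification of automorphic forms, II}, Amer. J. Math. \textbf{103} (1981), 777--815.

\bibitem{KP1}
J.~Kaczorowski and A.~Perelli, \emph{On the structure of the Selberg class, I: $0\le d\le1$}, Acta Math. \textbf{182} (1999), 207--241.

\bibitem{KP7}
J.~Kaczorowski and A.~Perelli, \emph{On the structure of the Selberg class, VII: $1<d<2$}, Ann. of Math. \textbf{173} (2011), 1397--1441.

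\bibitem{KNS}
A.~Kulikov, F.~Nazarov and M.~Sodin, \emph{Fourier uniqueness and non-uniqueness pairs}, arXiv:2306.14013.

\bibitem{Langlands}
R.~P. Langlands, \emph{On the notion of an automorphic representation}, Proc. Sympos. Pure Math. \textbf{33}, Part~1, Amer. Math. Soc., 1979, 203--207.

\bibitem{Pintz}
J.~Pintz, \emph{On Goldbach numbers in short intervals}, arXiv:2612.46954.

\bibitem{SV}
B.~Saffari and R.~C. Vaughan, \emph{On the fractional parts of $x/n$ and related sequences, II}, Ann. Inst. Fourier \textbf{27} (1977), no.~2, 1--30.

\bibitem{Seip}
K.~Seip, \emph{Universality and distribution of zeros and poles of some zeta functions}, J. Anal. Math. \textbf{141} (2020), 331--381.

\bibitem{Selberg}
A.~Selberg, \emph{On the normal density of primes in small intervals, and the difference between consecutive primes}, Arch. Math. Naturvid. \textbf{47} (1943), no.~6, 87--105.

\bibitem{Shahidi}
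F.~Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. \textbf{103} (1981), 297--355.

\bibitem{Titchmarsh}
E.~C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.

\end{thebibliography}

\end{document}
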